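\documentclass[12pt]{amsart}

\usepackage{amsthm, amsmath, amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\bb}{\mathfrak{b}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Sym}{Sym}

\title[Recognizing products of seven-spheres]{Recognizing products of seven-spheres among finite $H$-spaces}
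\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adams proved in 1960 that the seven-sphere is the only three-connected sphere with an $H$-space structure. In 1992, Lin and Williams conjectured that every six-connected finite $H$-space without two-torsion is homotopy equivalent to a product of seven-spheres. We prove this conjecture. The space need only be three-connected, and we make no associativity or primitivity assumption on its multiplication.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{finite $H$-space} is a space with the homotopy type of a connected finite complex and a continuous multiplication with unit. The spheres with this property were determined by J.F. Adams (see \cite{Adams60}):

\begin{theorem}[Adams, 1960]\label{thm:Adams}
If $n\geq 1$ and $\s^n$ is an $H$-space, then $n\in\{1,3,7\}$.
\end{theorem}

Among these, only $\s^7$ is three-connected. Lie groups provide no further three-connected examples. Indeed, Clark showed that $\pi_3\neq 0$ for every simply connected, non-contractible finite $H$-space whose multiplication is strictly associative (see \cite{Clark63}). Hemmi asked whether the products $(\s^7)^r$ are the only three-connected finite $H$-spaces (see \cite[(1.3)]{Hemmi85}), and Lin and Williams proposed the following (see \cite[Conjecture 1]{LW92}). We allow $r=0$ throughout.

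\begin{conjecture}[Lin--Williams, 1992]\label{con:LW}
A six-connected finite $H$-space with no two-torsion in its integral homology is homotopy equivalent to $(\s^7)^r$ for some $r$.
\end{conjecture}

\begin{example}[Two-torsion]
Dwyer and Wilkerson \cite{DW93} constructed a six-connected, two-complete loop space with mod $2$ cohomology $\Z_2[x_7]/(x_7^4)\otimes\Lambda(x_{11},x_{13})$. Here $\Z_2$ is the field with two elements. At the prime two, therefore, the assumption on torsion is essential.
\end{example}

The evidence for the conjecture is of two kinds. First, candidates with few generators, such as $\Lambda(x_7,x_{11})$, can be excluded using $K$-theory (see Hubbuck \cite{Hubbuck69} and the introduction of \cite{LW92}). Second, there are two results that allow any number of generators. Hemmi \cite[Theorem 1.4]{Hemmi85} reached the conclusion for three-connected $X$ whose mod $2$ and rational cohomology are primitively generated, provided that there is no mod $2$ generator in degree $15$. Lin and Williams \cite{LW92} reached it for six-connected $X$ with associative mod $2$ homology, provided that $\Sq^4H^7(X;\Z_2)=0$ and $\Sq^{15}H^{15}(X;\Z_2)=0$. Neither result applies, for instance, to a space with the mod $2$ cohomology of $\mathsf{Sp}(n)/\mathsf{Sp}(1)$ for $n\geq 4$. We prove the conjecture in full, and under Hemmi's weaker connectivity assumption:

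\begin{main}\label{thm:A}
A three-connected finite $H$-space with no two-torsion in its integral homology is homotopy equivalent to $(\s^7)^r$ for some $r$.
\end{main}

A simply connected finite $H$-space is two-connected by \cite{Browder61}. It follows that the first non-trivial homotopy group of a finite $H$-space without two-torsion lies in degree $1$, $3$, or $7$. Jeanneret and Lin \cite{JL92} obtained this conclusion under the different assumption that the mod $2$ homology is associative.

Nearly all of the work takes place at the prime two, where the statement is as follows.

\begin{main}\label{thm:B}
Let $X$ be a three-connected $H$-space of finite type such that $H^*(X;\Z_{(2)})$ is a free $\Z_{(2)}$-module of finite rank. Then $H^*(X;\Z_{(2)})$ is an exterior algebra on generators of degree seven.
\end{main}

As in the work of Thomas \cite{Thomas65} and Hubbuck \cite{Hubbuck69}, we study a truncated polynomial algebra associated to $X$. We arrange that this algebra is concentrated in degrees divisible by four. A certain secondary operation $L$ is then defined everywhere and is a derivation. We use $L$ to single out a generator $z$ of high degree and to show that one coefficient in the action of the Steenrod algebra on $z$ vanishes. The Adem relations and a version of Adams' decomposition of $\Sq^{2^r}$ force further coefficients to vanish, until we reach the contradiction $z^2=0$.

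Section \ref{sec:classical} recalls the case of spheres. Sections \ref{sec:general} and \ref{sec:calculations} are purely algebraic. Section \ref{sec:construction} constructs the algebra and proves Theorem \ref{thm:B}, and Section \ref{sec:odd} deduces Theorem \ref{thm:A}.

\section{Classical proof for spheres}\label{sec:classical}

We recall the argument of Adams and Atiyah \cite{AA66}. A multiplication on $\s^{2m-1}$ has a Hopf construction $\s^{4m-1}\to\s^{2m}$, whose mapping cone has $K$-theory $\Z[x]/(x^3)$. The Adams operations have the form
\[\psi^2x=2^mx+ax^2,\qquad \psi^3x=3^mx+bx^2,\]
and $a$ is odd because $\psi^2x\equiv x^2\bmod 2$. The two operations commute, so
\[3^m(3^m-1)a=2^m(2^m-1)b.\]
Hence $2^m$ divides $3^m-1$, and $m\in\{1,2,4\}$.

When there are several generators, each degree occurring between those of $x$ and $x^2$ contributes a further factor $3^i-1$ to the divisibility condition. The estimate thus becomes weaker as the number of generators grows. We keep the two inputs, namely the integrality of $\psi^3$ and the congruence for $\psi^2$, but we extract from them relations that do not depend on the number of generators. These are Lemmas \ref{lem:theta} and \ref{lem:Adams} below.

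\section{Results on Adams algebras}\label{sec:general}

Let $H$ be the quotient of a polynomial algebra over $\Z_{(2)}$, on finitely many generators of degree at least two, by the cube of its augmentation ideal. Write $S$ for the decomposable elements, $Q$ for the module of indecomposables, and $V=Q/2Q$. In particular, $V^0=V^1=0$. In the application, generators of degree $k$ correspond to generators of $H^*(X)$ of degree $4k-1$.

Let $R=\sum R^i$ be an algebra automorphism of $H$, where $R^i$ raises degrees by $i$ and $R^0=1$. Write $R^{-1}=\sum\bar R^i$ and $R(t)=\sum t^iR^i$. The coefficients of $R'(t)R(t)^{-1}$ are derivations, so there are derivations $d_j$ of $H\otimes\Q$ such that
\begin{equation}\label{eq:ODE}
iR^i=\sum_{j=1}^i2^{j-1}d_jR^{i-j}
\end{equation}
for all $i$. We put $D=d_1=R^1$ and $L=d_2$. Thus $R^2=L+D^2/2$.

\begin{definition}\label{def:Adams}
We call $H$ an \emph{Adams algebra} if the following hold.
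\begin{enumerate}
\item[(A1)] The reductions $\Sq^i$ of the $R^i$ make $H/2H$ an unstable algebra over the Steenrod algebra $\mathcal A$.
\item[(A2)] $R^ix\equiv 4R^{i-1}Dx \bmod 8$ whenever $i>\deg x$.
\item[(A3)] Every $d_j$ preserves $H$, and $d_j$ induces zero on $V$ for $j\geq3$.
\item[(A4)] The map $V\to S/2S$ induced by $d_3$ vanishes on $L^jV^3$ for all $j\geq0$.
\end{enumerate}
\end{definition}

The operations $R^i$ are of the kind introduced in \cite{Hubbuck69}. Note that $\bar R^i$ reduces to the conjugate $\chi(\Sq^i)$. Our algebraic result is the following.

\begin{theorem}\label{thm:algebra}
All generators of an Adams algebra have degree two.
\end{theorem}

Fix an Adams algebra. On $V^k$, write $\sigma=\Sq^{k-1}$. Since $\Sq^k$ vanishes on $V^k$, the module $V$ is the suspension of an unstable module whose top square is $\sigma$. Hence
\begin{equation}\label{eq:sigma}
\Sq^{2i}\sigma=\sigma\Sq^i\quad\text{on }V.
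\end{equation}
For $x\in H^k$, define $\theta x\in H^{2k}$ by
\[R^kx=x^2+2\theta x.\]
Call $x$ \emph{regular} if $\sigma x\in L^jV^3$ for some $j$. This includes the case $\sigma x=0$.

\begin{lemma}\label{lem:theta}
Let $x\in H^k$. Then $L\theta x$ is zero in $V$, and the following hold modulo two:
\begin{align}
D\theta x&=L\Sq^{k-1}x+x\,Dx,\label{eq:Dtheta}\\
L\theta x&=x\,Lx+(Dx)^2\qquad\text{if $x$ is regular.}\label{eq:Ltheta}
\end{align}
\end{lemma}

\begin{proof}
By (A2), Equation \eqref{eq:ODE} with $i=k+1$ reads $0\equiv D(x^2+2\theta x)+2LR^{k-1}x$ modulo four. This is \eqref{eq:Dtheta}. With $i=k+2$, it reads
\[4(k+2)R^{k+1}Dx\equiv 4DR^kDx+2L(x^2+2\theta x)+4d_3R^{k-1}x \pmod 8.\]
Since $D\Sq^k=(k+1)\Sq^{k+1}$ and $\Sq^{k+1}Dx=(Dx)^2$, we obtain
\[L\theta x\equiv x\,Lx+(Dx)^2+d_3\Sq^{k-1}x\pmod 2.\]
The last term is decomposable by (A3), and it vanishes for regular $x$ by (A4).
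\end{proof}

The next lemma is our version of Adams' decomposition. Let $W_g$ denote the sum of all words $d_{j_1}\cdots d_{j_g}$ of length $g$ and total degree $2g$. By (A3), $W_g=L^g$ on $V$.

\begin{lemma}\label{lem:Adams}
If $g\geq1$ is a power of two, then modulo four
\begin{align}
2R^{2g}+\sum_{g\leq l<2g}\binom lg R^l\bar R^{2g-l}&\equiv 2W_g,\label{eq:Adams}\\
\sum_{g\leq l\leq i}\binom lg R^l\bar R^{i-l}&\equiv 0\qquad\text{for }i>2g.\label{eq:Adem4}
\end{align}
\end{lemma}

\begin{proof}
Put $E(u)=\sum d_ju^{j-1}$, so that $R'(t)=E(2t)R(t)$. The $a$-th derivative of $R(t)$ is $E_a(2t)R(t)$, where $E_1=E$ and $E_{a+1}=2E_a'+E_aE$. Thus $E_a\equiv E^a\bmod 2$. Comparing coefficients of $t^{i-g}$ in $R^{(g)}(t)R(t)^{-1}/g!$, we see that $\sum_l\binom lgR^l\bar R^{i-l}$ is $2^{i-g}/g!$ times the coefficient of $u^{i-g}$ in $E_g$. The lemma follows because $g!$ is an odd multiple of $2^{g-1}$ and $\binom{2g}{g}\equiv2\bmod 4$.
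\end{proof}

We need some notation for functionals. A functional on $Q^k$ or $V^k$ is extended by zero to the other degrees, and $bD$ means $b\circ D$. Given functionals $b$ and $c$, define maps on $S=\Sym^2Q$, or on $S/2S$, by
\[\gamma_b(uv)=b(u)b(v),\qquad \partial_b(uv)=b(u)v+b(v)u,\qquad b\cdot c=c\circ\partial_b.\]
For a derivation $d$, we have $\gamma_bd=b\cdot bd$ and $(b\cdot c)d=bd\cdot c+b\cdot cd$. If $bd=0$, then $\partial_b$ commutes with $d$. Modulo two, $b\cdot b=0$.

Let $\bb_r$ be the right ideal $\sum_{j<r}\Sq^{2^j}\mathcal A$. If $m$ is an odd multiple of $2^r$, then the Adem relations and induction on $r$ give
\begin{equation}\label{eq:ideal}
\Sq^m\equiv\Sq^{2^r}\Sq^{m-2^r}\quad\text{and}\quad \Sq^{2^r}\Sq^{2^r}\equiv0\pmod{\bb_r}.
\end{equation}
The following restrictions are due to Thomas \cite{Thomas65}. We include a proof in Section \ref{sec:calculations}.

\begin{lemma}[Thomas]\label{lem:Thomas}
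Let $m$ be an odd multiple of $2^r$.
\begin{enumerate}
\item $\Sq^{2^r}V^m=0$.
\item If $m\neq2^r$, then $V^m=\Sq^{2^r}V^{m-2^r}$.
\item If $0<i<2^r$, then every Steenrod operation $V^{m-i}\to V^m$ is zero.
\item If $m=2k-1$, then $V^m=\sigma V^k$.
\end{enumerate}
\end{lemma}

In particular, $D$ vanishes on $V^{\odd}$ and maps $V^{\ev}$ onto $V^{\odd}$.

\begin{lemma}\label{lem:vanishing}
\leavevmode
\begin{enumerate}
\item If $w\in V^p$ satisfies $Dw=Lw=0$, and if $2^r$ divides $p$, then $\Sq^{2^r}w=0$.
\item If $D$ and $L$ vanish on $V^{\geq n}$, then so does every $\Sq^i$ with $i>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\Sq^1,\Sq^2,\Sq^4,\ldots,\Sq^g$ vanish on $w$, and evaluate \eqref{eq:Adams} on a lift of $w$ to $Q$. Each $\bar R^{2g-l}w$ has the form $2w_l$, and $L^gw=0$ in $V$. Hence $\Sq^{2g}w$ is a linear combination of the elements $\Sq^lw_l$ with $g\leq l<2g$. In Part (1), these vanish by Lemma \ref{lem:Thomas}(3) as long as $2g\leq2^r$. In Part (2), they vanish by induction on $g$.
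\end{proof}

For the rest of this section and the next, \emph{let $n$ be the largest degree of an element $\theta x$ such that $x$ is regular and $\theta x\neq0$ in $V$.} If there is none, put $n=0$. Otherwise $n$ is even and at least four. The proof of Theorem \ref{thm:algebra} has three steps:
\begin{itemize}
\item (Step 1) Show that $V^{\odd}$ vanishes above degree $n$ and that $L$ vanishes on $V^{\ev}$ above degree $n/2$.
\item (Step 2) Use the Adem relations to show that $n$ is zero or a power of two.
\item (Step 3) Treat these remaining cases with Lemma \ref{lem:Adams}.
\end{itemize}
Step 1 is the following lemma, whose proof we also postpone to Section \ref{sec:calculations}.

\begin{lemma}\label{lem:step1}
We have $V^p=0$ for odd $p>n$. Moreover, $L$ vanishes on $V^p$ for all even $p>n/2$ and for $p=n-2$.
\end{lemma}

Together with Lemma \ref{lem:vanishing}(2), this gives
\begin{equation}\label{eq:trivial}
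\Sq^iV^{\geq n}=0\quad\text{for all }i>0.
\end{equation}

\begin{lemma}\label{lem:step2}
The degree $n$ is zero or a power of two.
\end{lemma}

\begin{proof}
Suppose that $2^s<n<2^{s+1}$ and that $n$ is an odd multiple of $2^r$. We work modulo two. Choose a regular $x$ such that $z=\theta x$ is non-zero in $V^n$, and choose a functional $b$ on $V^n$ with $b(z)=1$. We have $bD=0$, and $bL=0$ by Lemma \ref{lem:step1}. Since $R^2-L$ commutes with $D$, the Milnor primitive $q_1=D\Sq^2+\Sq^2D$ equals $DL+LD$. Thus $\partial_b$ commutes with $D$, $L$, and $q_1$. The elements $Dz$ and $Lz$ are decomposable, with $\partial_bDz\in V^1=0$, and with $\partial_bLz=0$ by \eqref{eq:Ltheta}. Therefore
\begin{equation}\label{eq:corner}
\partial_bq_1z=0.
\end{equation}

As a complex with differential $D$, the space $V$ is a sum of cycles of even degree and of pairs $\{u,Du\}$ with $u$ of even degree. It follows that the homology of $\Sym^2V$ lies in even degrees. Hence $Dz=Dy$ for some decomposable $y$. Replace $z$ by $z+y$. Now $Dz=0$, and \eqref{eq:corner} still holds because $\partial_by\in V^0=0$.

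By \eqref{eq:trivial}, we may define $w_p=\partial_b\Sq^pz\in V^p$ for $p>0$. The relation
\begin{equation}\label{eq:commute}
\Sq^{p}D=D\Sq^{p}+q_1\Sq^{p-2}\qquad(p\text{ even})
\end{equation}
and Equation \eqref{eq:corner} show that
\[Dw_2=0\quad\text{and}\quad Dw_p=q_1w_{p-2}\quad\text{for even }p\geq4.\]
For even $p\leq2^s$, consider $u_p=\chi(\Sq^{2^s-p})Dw_p$. If $p\geq4$, then the conjugate of \eqref{eq:commute} gives
\[u_p=\chi(\Sq^{2^s-p})q_1w_{p-2}=u_{p-2}+D\chi(\Sq^{2^s-p+2})w_{p-2}.\]
The last term vanishes by Lemma \ref{lem:Thomas}(3) with $m=2^s$. Thus $Dw_{2^s}=u_{2^s}=u_2=0$.

Since $2^s>n/2$, Lemma \ref{lem:step1} gives $Lw_p=0$ for all even $p\geq2^s$. In this range, $Dw_{p+2}=LDw_p$, so $Dw_p=0$ by induction. Take $p=n-2^r$. By Lemma \ref{lem:vanishing}(1), $\Sq^{2^r}w_p=0$. On the other hand, $b\Sq^i=0$ for $0<i<2^r$ by Lemma \ref{lem:Thomas}(3). Using \eqref{eq:ideal}, \eqref{eq:trivial}, and the Cartan formula, we obtain the contradiction
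\[1=\gamma_b(\Sq^nz)=\gamma_b(\Sq^{2^r}\Sq^pz)=b(\Sq^{2^r}w_p)=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebra}]
Suppose that $V\neq V^2$. If $n>0$, put $m=n$ and let $z=\theta x$ be non-zero in $V^m$, with $x$ regular. If $n=0$, let $m$ be the top degree of $V$ and let $z\in H^m$ be non-zero in $V$. In the second case, $m$ is a power of two by \eqref{eq:trivial} and Lemma \ref{lem:Thomas}(2). So in both cases $m\geq4$ is a power of two, and the same two results give $V^p=0$ for $m<p<2m$.

Choose $b\colon Q^m\to\Z_{(2)}$ with $b(z)=1$. By Lemma \ref{lem:Thomas}(3), $bR^i$ is even for all $i>0$. By Lemma \ref{lem:step1} and (A3), every $bd_j$ is even as well. Extend $\gamma_b$ linearly to $H^{2m}$, and apply it to Equation \eqref{eq:Adams} with $g=m/2$, evaluated on $z$. Since $g\geq2$, the leftmost letter of each word in $W_g$ acts on a decomposable element, so $\gamma_b(W_gz)$ is even. Moreover, $\gamma_bR^l\equiv bR^l\partial_b\bmod 4$ on $S$. Hence
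\[2\equiv\sum_{m/2\leq l<m}\binom l{m/2}\,bR^l\big(\partial_b\bar R^{m-l}z\big)\pmod 4.\]
The element in parentheses has degree $m-l$, so the terms with $l>m/2$ vanish by (A2). We conclude that
\begin{equation}\label{eq:half}
bR^{m/2}v\equiv2\bmod 4,\quad\text{where } v=\partial_b\bar R^{m/2}z\in Q^{m/2}.
\end{equation}
In other words, $\theta v\neq0$ in $V$ for a lift of $v$ to $H$. If $n=0$, then $V^{\odd}=0$, so $v$ is regular and we contradict the definition of $n$. From now on, $m=n$. Equation \eqref{eq:Ltheta} then gives $\partial_bLz\equiv b(Lx)x\equiv0\bmod 2$. We will show that $v$ is even. This contradicts \eqref{eq:half}, because $R^{m/2}$ is even on $Q^{m/2}$.

First we prove that
\begin{equation}\label{eq:four}
bR^i\equiv0\bmod4\quad\text{for }0<i<m/2.
\end{equation}
Let $b_i$ be the reduction of $bR^i/2$, which is a functional on $V^{m-i}$. If $i$ is not a power of two, apply \eqref{eq:Adem4} with $g$ the largest power of two dividing $i$. This expresses $b_i$ as a linear combination of the $b_l\chi(\Sq^{i-l})$ with $0<l<i$. Now let $g\leq m/4$ be a power of two, and assume that $b_l=0$ for $0<l<g$. By Lemma \ref{lem:Thomas}(3), $b_g$ vanishes on the image of every operation of positive degree less than $g$. Hence $b_i=0$ for $g<i<2g$, and \eqref{eq:Adams} reduces to $0=b_g\chi(\Sq^g)=b_g\Sq^g$. Since $V^{m-g}=\Sq^gV^{m-2g}$, we have $b_g=0$. This proves \eqref{eq:four} by induction.

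It follows that $\partial_b$ commutes with every $R^i$ modulo two, and with $R^i$ modulo four when $i<m/2$. We have $\partial_b\Sq^1z\in V^1=0$. Suppose that $\partial_b\Sq^iz=0$ for $i=1,2,4,\ldots,g$, where $g\leq m/4$. Then $\partial_b\bar R^{2g-l}z$ is even for $g\leq l<2g$, and $R^l\colon Q^{2g-l}\to Q^{2g}$ is even by Lemma \ref{lem:Thomas}(3). Therefore \eqref{eq:Adams} gives
\[\partial_b\Sq^{2g}z=\partial_bW_gz=\sum d_{j_1}\cdots d_{j_{g-1}}(\partial_bd_{j_g}z)\quad\text{in }V^{2g}.\]
In a non-zero term, the first $g-1$ letters are all $D$ or $L$ by (A3). None of them is $D$, since the leftmost such letter would act on $V^{\odd}$. The only remaining term is $L^{g-1}\partial_bLz=0$. By induction, $\partial_b\Sq^iz=0$ for every power of two $i\leq m/2$. Hence $\partial_b\chi(\Sq^{m/2})z=0$, which says that $v$ is even.
\end{proof}

\section{Calculations}\label{sec:calculations}

In this section we prove Lemmas \ref{lem:Thomas} and \ref{lem:step1}. We work modulo two unless we say otherwise.

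\begin{proof}[Proof of Lemma \ref{lem:Thomas}]
We prove (1)--(3) by induction on $r$. Part (1) for smaller values of $r$ shows that $\bb_rV$ vanishes in all degrees divisible by $2^r$. This gives (3). By \eqref{eq:ideal}, it also shows that (2) implies (1) when $m\neq2^r$. When $m=2^r$, Part (1) holds because squares are decomposable.

For (2), use downward induction on $m$. Suppose that $b\Sq^{2^r}=0$ and $b(x)=1$ for some functional $b$ on $V^m$ and some $x$. Then $\gamma_b$ vanishes on $\Sq^{2^j}S$ for all $j\leq r$. For these $j$, the two induction hypotheses give $V^{2m-2^j}\subseteq\Sq^{2^j}V$, and so
\[\Sq^{2^j}H^{2m-2^j}\subseteq\Sq^{2^j}S+\bb_jH\]
by \eqref{eq:ideal}. Applying this for $j=r,r-1,\ldots,0$ to $x^2=\Sq^mx\in\bb_{r+1}H$, we find that $x^2\in\sum_{j\leq r}\Sq^{2^j}S$. This contradicts $\gamma_b(x^2)=1$.

For (4), we use the Milnor derivations $q_0=\Sq^1$ and $q_i=[\Sq^{2^i},q_{i-1}]$. If $u$ has degree $k$ and $i\geq1$, then $q_i\Sq^{k-1}u=(q_{i-1}u)^2$, as one checks on a product of $k$ classes of degree one. We claim that $V^m\subseteq q_iV$ for odd $m>2^{i+1}$. For $i=0$, this is (2). In general, use induction on $i$ and downward induction on $m$. If $b\neq0$ is a functional on $V^m$ with $bq_i=0$, choose $u$ of degree $k$ with $b(q_{i-1}u)=1$. The element $\Sq^{k-1}u$ has odd degree $2m-2^{i+1}+1>m$, so it equals $q_iv+y$ with $y$ decomposable. Then $(q_{i-1}u)^2=q_iy$, and applying $\gamma_b$ gives $1=0$. This proves the claim.

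Now we prove (4) by induction on $m$. Write $m+1$ as an odd multiple of $2^s$. If $m+1=2^s$, then (2) gives $V^m=\Sq^1\Sq^2\cdots\Sq^{2^{s-2}}V^{2^{s-1}}=\sigma V^{2^{s-1}}$. Otherwise $m>2^{s+1}$, and every element of $V^m$ has the form $q_su$. Here $\Sq^{2^s}u=0$ by (1), so $q_su=\Sq^{2^s}q_{s-1}u$. The element $q_{s-1}u$ lies in $\sigma V$ by induction, and \eqref{eq:sigma} finishes the proof.
\end{proof}

We turn to Lemma \ref{lem:step1}. Choose a homogeneous Jordan basis of $V$ for the nilpotent map $L$. It consists of \emph{strings}
\[e_a\mapsto e_{a+2}\mapsto\cdots\mapsto e_{a'}\mapsto0,\]
where subscripts denote degrees. We call such a string odd or even according to the parity of $a$. For a given string, let $\varepsilon_p$ be the coordinate functional dual to $e_p$, and put $\varepsilon_p=0$ if $p$ does not occur.

\begin{claim}\label{cl:string}
Let $x\in H^k$ be regular with $\theta x=0$ in $V$. For every string with $2k+2\leq a+a'$, we have $\varepsilon_k(x)=\varepsilon_{k+1}(Dx)=0$.
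\end{claim}

\begin{proof}
Define a functional on $\Sym^2V$ by $\Phi(uv)=\sum_{p+q=2k+2}\varepsilon_p(u)\varepsilon_q(v)$. The sum may be taken over $p,q\geq a$, and then automatically $p,q\leq a'$. In this range $\varepsilon_pL=\varepsilon_{p-2}$, so
\[\Phi(L(uv))=2\sum_{p+q=2k}\varepsilon_p(u)\varepsilon_q(v)=0.\]
Applying $\Phi$ to \eqref{eq:Ltheta} gives $\varepsilon_k(x)+\varepsilon_{k+1}(Dx)=0$. One of the two terms is zero by parity.
\end{proof}

\begin{claim}\label{cl:odd}
Every odd string satisfies $a+a'\leq n+2$.
\end{claim}

\begin{proof}
Choose an odd string for which $a+a'$ is maximal, and define $k$ by $2k+2=a+a'$. By maximality, any string passing through the degree $2k-1=a+a'-3$ starts in degree three. Hence all elements of degree $k$ are regular. If $k$ is odd, let $x$ be a lift of $e_k$. If $k$ is even, choose $x$ with $Dx=e_{k+1}$ in $V$. In both cases, Claim \ref{cl:string} shows that $\theta x\neq0$ in $V$. Thus $2k\leq n$.
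\end{proof}

Odd strings have $a\geq3$. It follows that $V^p=0$ for odd $p>n$, which is the first assertion of Lemma \ref{lem:step1}. It also follows that every string through degree $n-1$ starts in degree three. In particular, all elements of degree at least $n/2$ are regular.

The map $D$ is divisible by two on $Q^{\odd}$. Let $\Delta\colon V^{\odd}\to V^{\ev}$ be the reduction of $D/2$. Then
\begin{equation}\label{eq:Delta}
\Sq^2+L=\Delta D\quad\text{on }V^{\ev},\qquad \Sq^2+L=D\Delta\quad\text{on }V^{\odd}.
\end{equation}
By Lemma \ref{lem:Thomas}(1), $L=\Delta D$ in degrees congruent to two modulo four.

\begin{claim}\label{cl:Delta}
If $k\equiv3\bmod4$, then $\Delta\colon V^k\to V^{k+1}$ vanishes on $LV^{k-2}$ and on $\ker\sigma$.
\end{claim}

\begin{proof}
For $y\in H$ of any odd degree $l$, Equation \eqref{eq:ODE} and the relation $\Sq^{l-2}=D\Sq^{l-3}$ give
\begin{equation}\label{eq:thetaodd}
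l(y^2+2\theta y)\equiv DR^{l-1}y+2LDR^{l-3}y\pmod4.
\end{equation}
Hence $\theta y=\Delta\sigma y$ in $V$. By Lemma \ref{lem:Thomas}(4), every element of $V^{k-2}$ has the form $\sigma y$ with $y$ of odd degree. Since $L\theta=0$ in $V$, we have $L\Delta=0$ on $V^{k-2}$. Moreover, $\Sq^2\sigma y=\sigma Dy=0$, so $L=D\Delta$ on $V^{k-2}$. Therefore $\Delta L=(\Delta D)\Delta=L\Delta=0$ on $V^{k-2}$.

Next let $y\in H^k$ satisfy $\sigma y=0$ in $V$. Modulo two, every element of odd degree in $H$ is the sum of a $D$-boundary and a decomposable element, so $DH^{\odd}=DS^{\odd}$. Hence there are $u,u'\in S$ with $DR^{k-1}y\equiv Du\bmod4$ and $DR^{k-3}y\equiv Du'\bmod2$. Equation \eqref{eq:thetaodd} becomes
\[Du\equiv y^2\quad\text{and}\quad\theta y\equiv\tfrac12(Du-ky^2)+LDu'\pmod2.\]
Let $b\colon Q^{k+1}\to\Z_{(2)}$ be any functional, and put $c=b\Delta$. Apply $\gamma_bL=b\cdot bL$ to the second congruence. The left side gives $b(Dy)^2\equiv0$ by \eqref{eq:Ltheta}. On the right, $y^2$ contributes nothing for degree reasons. Neither does $LDu'$, since every functional on $V^{\ev}$ vanishes on the image of $D$. Using $bL=cD$ and $bL\Delta=0$, we are left with
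\[0=(b\Delta\cdot bL+b\cdot bL\Delta)(u)=(c\cdot cD)(u)=\gamma_c(Du)=c(y).\]
As $b$ was arbitrary, $\Delta y=0$.
\end{proof}

\begin{claim}\label{cl:even}
The map $L$ vanishes on $V^p$ in each of the following cases:
\begin{enumerate}
\item $p\equiv2\bmod4$, $2p\geq n-2$, and $(n,p)\neq(6,2)$.
\item $p\equiv0\bmod4$, $2p>n$, and $(n,p)\neq(6,4)$.
\end{enumerate}
\end{claim}

\begin{proof}
For (1), it suffices to show that $\Delta$ vanishes on $V^k$, where $k=p+1$. If $2p\geq n$, then $\sigma V^k\subseteq V^{2p+1}=0$, and Claim \ref{cl:Delta} applies. Otherwise $k=n/2\geq7$. Let $Y\subseteq V^k$ be spanned by the members of degree $k$ of the strings that run from degree $3$ to degree $n-1$. Then $Y\subseteq LV^{k-2}$ and $\dim Y=\dim V^{n-1}$. By Claim \ref{cl:string}, $\theta=\Delta\sigma$ is injective on $Y$. Thus $\sigma Y=V^{n-1}$ and $V^k=Y+\ker\sigma$, so Claim \ref{cl:Delta} applies again.

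For (2), suppose that some string contains $e_p$ and $e_{p+2}$. Since $2p>n$, a lift of $e_p$ is regular and is sent to zero in $V$ by $\theta$. By Claim \ref{cl:string}, the string cannot start in degree $p$. Hence $L$ is non-zero on $V^{p-2}$, which contradicts (1).
\end{proof}

To finish the proof of Lemma \ref{lem:step1}, one case remains.

\begin{claim}
If $n=6$, then $L$ vanishes on $V^4$.
\end{claim}

\begin{proof}
Let $f$ be a functional on $V^6$. On $V^3$ we have $\sigma=\Sq^2$, so Claim \ref{cl:Delta} provides a functional $g$ on $V^5$ with $fL\Delta=g\Sq^2$. Define functionals on $V^4$ and $V^3$ by
\[b=fL+gD\quad\text{and}\quad c=gL.\]
By \eqref{eq:Delta}, $b\Delta=c$, and hence $bL=cD$. In addition, $bD$, $fD$, and $cL$ are zero. The functionals $\Phi=b\cdot f$ and $\Psi=b\cdot g+c\cdot f$ therefore satisfy
\[\Phi L+\Psi D=b\cdot(fL+gD)=0,\qquad \Psi L=cD\cdot g+c\cdot(b+fL)=(c\cdot g)D.\]
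Let $z\in H^4$. Then $z$ is regular, $\theta z$ and $\Sq^3z$ are decomposable, and $D\Sq^3z=0$. Lemma \ref{lem:theta} gives
\[0=\Phi(L\theta z)+\Psi(D\theta z)=b(z)f(Lz)+b(z)g(Dz)=b(z)^2.\]
Thus $b=0$, and so $gL=b\Delta=0$. Since $V^5=LV^3$, we get $g=0$ and finally $fL=0$.
\end{proof}

\section{Construction of the Adams algebra}\label{sec:construction}

Let $X$ be as in Theorem \ref{thm:B}, with multiplication $\mu$. Cohomology and $K$-theory are localized at two. By the theorems of Hopf and Borel, $H^*(X)$ is an exterior algebra on generators of odd degree, and hence so is $K^*(X)$. If the generators are primitive, then the projective plane of $X$ provides a truncated polynomial algebra (see \cite{BT63}). In general they are not, so we restrict $\mu$ to a product of suspensions and keep track of the error terms.

It is convenient to handle cohomology and $K$-theory together. By a \emph{pair} $M$ we mean a finite-dimensional rational vector space, graded by \emph{weight}, together with two $\Z_{(2)}$-lattices $M_H$ and $M_K$. An element has \emph{filtration} at least $m$ if it has no components of weight below $m$. We require the following.
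\begin{enumerate}
\item[(P1)] $M_H$ is graded. In weight $m$, it consists of the components $\xi_m$ of the elements $\xi\in M_K$ of filtration at least $m$.
\item[(P2)] $M_K$ is preserved by the maps $\psi^q$, $q\in\Z$, which multiply weight $m$ by $q^m$.
\item[(P3)] For $\xi$ as in (P1), we have $2^i\xi_{m+i}\in M_H$. With weight $m$ placed in degree $2m$, the formula $\chi(\Sq^{2i})\xi_m=2^i\xi_{m+i}$ makes $M_H/2$ an unstable $\mathcal A$-module.
\end{enumerate}
If $Y$ is a finite complex without two-torsion, then $\tilde H^{\ev}(Y)$ and the Chern character of $\tilde K^0(Y)$ form a pair $h^{\ev}(Y)$. Here (P3) is Adams' integrality theorem \cite{Adams61}. We put $h^{\odd}(Y)=h^{\ev}(\Sigma Y)$, so that degree $2m-1$ has weight $m$.

A morphism of pairs is a graded linear map that preserves the lattices $M_K$. It then preserves the lattices $M_H$ and commutes with Steenrod squares. We call it surjective if it is so on $M_H$. In that case it is surjective on each filtration level of $M_K$, and its kernel is a pair. In particular, we can form fiber products along surjections. Likewise, a morphism that is split injective on $M_H$ has a pair as its cokernel.

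Let $I=h^{\ev}(X)\oplus h^{\odd}(X)$ be the augmentation ideal.

\begin{claim}
There is a pair $P\subseteq I^{\odd}$ such that $I=\bigoplus_{a\geq1}\Lambda^aP$.
\end{claim}

\begin{proof}
Let $\rho\colon I^{\odd}\to(I^3)^{\odd}$ be the composite of $\mu^*$, the projection onto $I^{\ev}\otimes I^{\odd}$, and the product. For odd $a$, it acts on $I^a/I^{a+1}$ by $2^{a-1}-1$. So it restricts to an automorphism of $(I^3)^{\odd}$, and we may take $P=\ker\rho$.
\end{proof}

Let $\Gamma^2P$ be the kernel of $P\otimes P\to\Lambda^2P$, and consider the exact sequence $0\to G\to T\to T'\to0$ given by
\[G=(\Gamma^2P\otimes P)\oplus(P\otimes\Gamma^2P),\quad T=P^{\otimes3}\oplus P^{\otimes3},\quad T'=(\Lambda^2P\otimes P)\oplus(P\otimes\Lambda^2P).\]
Weights are taken from the smash powers of $X$. A tensor of elements of weights $m_i$ thus has weight $m_1+m_2-1$ in $\Gamma^2P$ and weight $m_1+m_2+m_3-1$ in $T$. In $\Sym^2P$, on the other hand, we let weights add. Let $\kappa\colon P\to T'$ be the component of $\mu^*$ in $T'$.

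\begin{claim}\label{cl:B}
There is an exact sequence of pairs
\[0\to\Sym^2P\to B\to P\times_{T'}T\to0\]
with the following properties. For the product $B\otimes B\to P\otimes P\to\Sym^2P$, we have $\psi^2\xi\equiv\xi^2\bmod 2B_K$ for all $\xi\in B_K$, and $B_H/2$ is an unstable algebra without unit.
\end{claim}

\begin{proof}
The Eilenberg--Moore spectral sequence for $\Omega X$ collapses. So $H^*(\Omega X)$ is free and lies in even degrees, and the cohomology suspension is split injective on $P_H$. Let $\Omega\to\Omega X$ be a finite homology section of large dimension, put $A=\Sigma\Omega$, and regard the evaluation map $e\colon A\to X$ as an inclusion. The map $e^*$ kills $I^2$ and embeds $P$ in $N=h^{\odd}(A)$.

Let $C$ be the mapping cone of the Hopf construction $\Sigma A\wedge A\to\Sigma X$ of $\mu\circ(e\times e)$, and put $Z=h^{\odd}(X\wedge X,A\wedge A)$. The Hopf construction factors through $\Sigma X\wedge X$, so the exact sequences
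\begin{gather*}
0\to(N\otimes N)/\langle x\otimes x'-x'\otimes x : x,x'\in P\rangle\xrightarrow{\ \delta\ }h^{\ev}(C)\to I^{\odd}\to0,\\
0\to(N\otimes N)/(P\otimes P)\xrightarrow{\ \delta\ }Z\to(I\otimes I)^{\odd}\to0
\end{gather*}
are related by a map that is the reduced coproduct on the right. All spaces here have torsion-free cohomology. It follows that
\begin{equation}\label{eq:surj}
h^{\ev}(C)\to I^{\odd}\times_{(I\otimes I)^{\odd}}Z
\end{equation}
is surjective with kernel $\Sym^2P$. If two classes on $C$ restrict to $x,x'\in P$, then their product is $\delta(x\otimes x')$, up to a universal sign. This is the usual computation with the two cones of $\Sigma X$, as in \cite{BT63}.

Since $A$ is a union of two cones, the cup product lifts to a relative product $*\colon I\otimes I\to h(X,A)$ with $(uv)*w=u*(vw)$. Use $*$ on the first two factors in the first summand of $T$, and on the last two factors in the second. This defines a morphism $\lambda\colon T\to Z$ lifting $T\to T'\subseteq(I\otimes I)^{\odd}$. The other summands $\Lambda^aP\otimes\Lambda^{a'}P$ of $(I\otimes I)^{\odd}$ lift to $Z$ themselves. To see this, we may assume that $a$ is even, and we use
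\[x_1\cdots x_a\otimes v\mapsto(x_1*(x_2\cdots x_a))\times v.\]
For $a\geq4$, the right side is alternating in the $x_i$ because $x_1*(x_2\cdots x_a)=(x_1\cdots x_{a-1})*x_a$. For $a=2$ and $a'\geq3$, it is alternating because $x*x\in\delta N$ and $e^*v=0$.

These lifts define a morphism from $P\times_{T'}T$ to the target of \eqref{eq:surj}. Let $B$ be the pullback of \eqref{eq:surj} along it. Then $B$ is a subring of $h^{\ev}(C)\oplus T$, where $T$ has the zero product, and the quotient is torsion-free. Both required properties hold in this larger ring, since $T$ is a summand of the cohomology of a suspension.
\end{proof}

We need a description of $B_0=\ker(B\to P)$, which is an extension of $G$ by $\Sym^2P$. Let $F$ consist of the $(u,g)\in N\oplus\Gamma^2P$ such that $\delta u$ is the image of $g$ under $*$. This is an extension of $\Gamma^2P$ by $P$. The map $(u,g)\otimes x\mapsto(\delta(u\otimes x),g\otimes x)$ and its mirror image define a surjection
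\begin{equation}\label{eq:B0}
(F\otimes P)\oplus(P\otimes F)\to B_0.
\end{equation}
On each copy of $P\otimes P$, it is the projection to $\Sym^2P$ up to sign, and it induces the identity on the quotient $G$.

Identify $N$ with the reduced cohomology of $\Omega$, and write $\smile$ for the cup product of $\Omega$. For $x,x'\in P$, we have the shuffle formula
\[x*x'+x'*x=\delta(x\smile x'),\]
up to a universal sign that plays no role. It is enough to check this with differential forms. If $\alpha=\int_0^te^*x$ and $\alpha'=\int_0^te^*x'$ on $[0,1]\times\Omega$, then $x*x'$ is represented by $(xx',\alpha\,d\alpha')$, and $\alpha\,d\alpha'+\alpha'\,d\alpha=d(\alpha\alpha')$. Consequently, $F\to\Gamma^2P$ has the graded rational section
\[s(x\otimes x)=(\tfrac12\,x\smile x,\;x\otimes x).\]
It is integral on the elements $x\otimes x'+x'\otimes x$. The second Adams operation of $\Omega$ acts on $P_K$ as $\psi^2/2$, and it agrees with the cup square modulo two. Hence
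\begin{equation}\label{eq:s}
s(x\otimes x)\in F_K+\tfrac14\psi^2x\quad\text{for }x\in P_K.
\end{equation}

\begin{claim}\label{cl:oddweight}
Every element of odd weight in $P_H/2$ lies in the image of $\Sq^2$.
\end{claim}

\begin{proof}
We work with the lattices $M_H$ modulo two, on which $\Sq^2$ is a differential satisfying the Leibniz rule. Let $m$ be the largest odd weight in which the claim fails. Then $m\geq3$. Choose a functional $b\neq0$ on $P$ in weight $m$ with $b\Sq^2=0$.

Splitting $P$ into trivial and free summands for $\Sq^2$, we see that the homology of $\Gamma^2P$ is spanned by elements $x\otimes x'+x'\otimes x$ and $x\otimes x$, where $x$ and $x'$ are homogeneous cycles. Those of the first kind lift to cycles in $F$ by means of $s$. Those of the second kind have odd weight, so $\Sq^2$ of a lift has even weight. It follows that $b$ vanishes on $P\cap\Sq^2F$. Thus $b$ extends to a functional $\tilde b$ on $F$ with $\tilde b\Sq^2=0$. By \eqref{eq:B0}, the functionals $\tilde b\otimes b$ and $b\otimes\tilde b$ define a functional $\beta$ on $B_0$ that extends $\gamma_b$ and satisfies $\beta\Sq^2=0$.

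Choose $\xi\in B$ of weight $m$ whose image $x\in P$ has $b(x)=1$. The element $\Sq^{2m-2}\xi$ has odd weight $2m-1>m$, so it lies in $\Sq^2B+B_0$. Hence $\xi^2=\Sq^2\Sq^{2m-2}\xi$ lies in $\Sq^2B_0$. This contradicts $\beta(\xi^2)=1$.
\end{proof}

Put $\tau=\psi^{-1}$. If $x\in P_K$ has even filtration $m$, then the component of $(1-\tau)x$ in weight $m+1$ reduces to $\Sq^2x_m$. By Claim \ref{cl:oddweight}, the part of $P$ in odd weights is therefore a pair $P^-$, with $P^-_K=(1-\tau)P_K$. Put $P_+=P/P^-$, and define $G_+$, $T_+$, and $T_+'$ using $P_+$ in place of $P$. The weights of $P_+$ are even and at least four, so the weights of $T_+$ and $T'_+$ are odd and at least $11$. We keep the name $\kappa$ for the map $P\to T_+'$.

The kernel $G^-_K$ of $G_K\to(G_+)_K$ is spanned by the elements
\[(y\otimes x+x\otimes y)\otimes x',\qquad(y\otimes y)\otimes x,\qquad(x\otimes x)\otimes y\]
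and their mirror images, where $y\in P_K^-$ and $x,x'\in P_K$. By \eqref{eq:B0} and \eqref{eq:s}, the section $s$ lifts all of these integrally to $B/(P^-P)$. Dividing by the image of this lift, we obtain a quotient ring $B'$ of $B$ and an exact sequence of pairs
\[0\to\Sym^2P_+\to B'\to P\times_{T_+'}T_+\to0.\]
Write $S=\Sym^2P_+$, and let $\eta\colon B'\to T_+$ be the projection.

Define $H$ to be the part of $B'_H$ in even weights, with a unit adjoined, and assign degree $k$ to weight $2k$. This is a truncated polynomial algebra with indecomposables $Q=(P_+)_H$. Its generators of degree $k$ correspond to the generators of $H^*(X)$ of degree $4k-1$.

To define $R$, choose $x_i\in P_K$, of filtration $2k_i$, whose leading terms form a basis of $Q$. Choose also a linear section $\iota\colon(T'_+)_K\to(T_+)_K$ that preserves filtration. Lift each $x_i$ to an element $\xi_i\in B'_K$ of filtration $2k_i$ with $\eta\xi_i=\iota\kappa x_i$. Let $\pi=(1+\tau)/2$ be the projection onto even weights, and let $\varphi$ be the algebra automorphism of $H\otimes\Q$ that sends the leading term of $\xi_i$ to $\pi\xi_i$. Write
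\[\varphi=\sum4^{-j}\bar R^j,\]
where $\bar R^j$ raises degrees by $j$. By (P3), $\sum\bar R^j$ is an algebra automorphism of $H$. We let $R$ be its inverse.

The lattice $\varphi(H)$ need not be preserved by $\psi^3$. The next claim bounds the failure.

\begin{claim}\label{cl:error}
If $\xi\in B'_K$, and if $\eta\xi$ is congruent modulo two to an element of filtration at least $2l-1$, then $\pi\xi\in\varphi(H)+\frac12y$ for some $y\in S_K$ of filtration at least $2l$.
\end{claim}

\begin{proof}
The $x_i$ and the $(1-\tau)x_i$ span $P_K$. Hence $\xi=\sum a_i\xi_i+\sum a_i'(1-\tau)\xi_i+\zeta$, where $\zeta$ lies in $J=\ker(B'_K\to P_K)$. The map $\pi$ sends the first sum into $\varphi(H)$ and the second to zero. Since $\tau=-1$ on $T_+$, the map $\eta$ sends both sums into the image of $\iota$. So $\eta\zeta$ is the projection of $\eta\xi$ to $G_+$ along the image of $\iota$. It follows that $\zeta\in S_K+2J+\zeta'$ for some $\zeta'\in J$ of filtration at least $2l-1$. Finally, $2\pi J=(1+\tau)J\subseteq S_K\subseteq\varphi(H)$, so we may take $y=2\pi\zeta'$.
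\end{proof}

\begin{claim}\label{cl:axioms}
$H$ is an Adams algebra.
\end{claim}

\begin{proof}
For (A1), consider the kernel of $\eta$ on $B'_H/2$. This is an unstable algebra containing all even weights. By Claim \ref{cl:oddweight}, its part in odd weights is the image under $\Sq^2$ of its part in even weights. The odd part is therefore killed by $\Sq^{4i+2}=\Sq^2\Sq^{4i}$, and it is an $\mathcal A$-invariant ideal. The quotient is the augmentation ideal of $H/2H$, concentrated in degrees divisible by four. After regrading, $\Sq^{4i}$ becomes $\Sq^i$, and (P3) says that $\bar R^i$ reduces to $\chi(\Sq^i)$. This proves (A1).

Put $f_j(t)=\sum_it^iR^{j-i}\bar R^i$. For $j>0$, we have $f_j(1)=0$ and $f_j'(1)=-2^{j-1}d_j$. For $x\in H^k$,
\begin{equation}\label{eq:psi}
\varphi^{-1}\psi^q\varphi(x)=q^{2k}\sum_j4^{-j}f_j(q^2)x.
\end{equation}

For (A2), write $\psi^2\xi_i=\xi_i^2+2\xi$. The operation $\psi^2$ is even on $P_K$, so it is divisible by four on $(T_+)_K$. Thus $\eta\xi$ is even, and $\pi\xi\in\varphi(H)$ by Claim \ref{cl:error}. It follows that $\varphi^{-1}\psi^2\varphi(x)\equiv x^2\bmod 2H$, first for the generators and then for all $x$. By \eqref{eq:psi}, $f_j(4)x\equiv0\bmod8$ for $j>k$. Since $f_j(4)\equiv R^j-4R^{j-1}D\bmod 16$, this is (A2).

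Next we consider $\psi^3$. Taylor's formula gives
\begin{equation}\label{eq:nine}
f_j(9)\equiv-2^{j+2}d_j\pmod{64}.
\end{equation}
The lattice $(P_+)_K$ is preserved by $\psi^3$. By \eqref{eq:psi} and \eqref{eq:nine}, the map $\psi^3-1$ on $(P_+)_K/2$ raises filtration by at least four, with leading term $L$. Hence it also raises filtration by at least four on $(T_+)_K/2$ and $(T'_+)_K/2$. The element $\eta\xi_i$ has filtration at least $2k_i+1$. If $q$ is a power of three, Claim \ref{cl:error} therefore applies to $(\psi^q-1)\xi_i$ with $l=k_i+3$. For all $a\geq0$, we conclude that
\[f_2(9^a)\equiv0\bmod16\ \text{ and }\ f_j(9^a)\equiv0\bmod2^{2j-1}\ \text{ on }H,\qquad f_j(9^a)\equiv0\bmod2^{2j}\ \text{ on }Q.\]
The first congruence and \eqref{eq:nine} show that $L$ preserves $H$. For $j\geq3$, use Newton's interpolation formula
\[f_j(t)=\sum_{a\geq1}u_a\,(t-1)(t-9)\cdots(t-9^{a-1}).\]
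Write $\nu$ for the $2$-adic valuation, and recall that $\nu(9^a-1)=3+\nu(a)$. The operator $u_a$ is integral. As a divided difference of $f_j$, it is also divisible by $2^{2j-1-3a-\nu(a!)}$. Its contribution to $f_j'(1)$ is therefore divisible both by $2^{3(a-1)}$ and by $2^{2j-4-\nu(a)}$. If $\nu(a)\leq j-3$, the second exponent is at least $j-1$. Otherwise $a\geq2^{j-2}$, and the first exponent is at least $j$. Hence $d_j$ preserves $H$. On $Q$, the second exponent improves by one, so $d_j$ is even on $Q$. This proves (A3).

For (A4), note that $\kappa(1-\tau)=2\kappa$. So $\kappa$ induces a map $(P_+)_K/2\to(T_+')_K/2$ that commutes with $\psi^3$. Let $y\in(P_+)_K$ represent a class $v\in V^3$, and put $k=3+2j$. Modulo two, $(\psi^3-1)^jy$ is the image of some $\xi=\sum_{k_i\geq k}a_i\xi_i$, whose component $x\in H^k$ represents $L^jv$. The weights of $T'_+$ are at least $11$, so $\eta\xi$ has filtration at least $11+4j=2k+5$ modulo two. By Claim \ref{cl:error}, $\varphi^{-1}\psi^3\pi\xi$ is integral in degree $k+3$. The same is true of $\varphi^{-1}\psi^3\pi\xi_i$ when $k_i>k$. Hence $f_3(9)x\equiv0\bmod64$, and $d_3x$ is even by \eqref{eq:nine}.
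\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Claim \ref{cl:axioms} and Theorem \ref{thm:algebra}, the only even weight of $P$ is four. By Claim \ref{cl:oddweight}, the only possible odd weight is five. If it occurs, then there is an element $y=\Sq^2\xi$ of weight five in $B_H/2$ with non-zero image in $P_H/2$, and so $y^2\neq0$. However, $\Sq^2y=0$, and $\Sq^4y=0$ because $B$ vanishes in weight seven. Hence
\[y^2=\Sq^{10}y=\Sq^4\Sq^2\Sq^4y+\Sq^8\Sq^2y=0,\]
a contradiction. Thus all generators of $H^*(X)$ have weight four, that is, degree seven.
\end{proof}

\section{Odd primes and a remaining question}\label{sec:odd}

At an odd prime $p$, we only need the following consequence of Browder's description of the Bockstein spectral sequence (see \cite{Browder63}). If the integral homology of a finite $H$-space has $p$-torsion, then its rational cohomology has an exterior generator whose degree is congruent to $-1$ modulo $2p$.

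\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:B}, all rational generators have degree seven. Since $8$ is not divisible by $2p$ for any odd prime $p$, the homology of $X$ is torsion-free. Hence $H^*(X;\Z)$ is an exterior algebra on $r$ generators of degree seven. By the Hurewicz theorem, $X$ is six-connected and $\pi_7(X)\cong\Z^r$. Multiplying representatives of a basis, with any bracketing, gives a map $(\s^7)^r\to X$. It induces an isomorphism on $H^7$ and therefore on all of integral cohomology. Both spaces are simply connected, so it is a homotopy equivalence.
\end{proof}

When $X$ has generators of degree three, strings may start in degree one, as they do for $\mathsf{Sp}(n)$. Our argument then gives no contradiction, and one expects a classification instead. The question below is the analogue for $H$-spaces of the problem studied for loop spaces in \cite{LW91}. Theorem \ref{thm:A} answers it in the three-connected case.

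\begin{question}
Does every finite $H$-space without two-torsion have the rational cohomology of a product of circles, special unitary groups, symplectic groups, and seven-spheres?
\end{question}

\end{document}
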